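# Spectral Lie algebras form a free ∞-topos

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

"Category" means ∞-category. A *tensor category* is a stable presentable category with a nonunital symmetric monoidal structure that preserves colimits in each variable. A *tensor functor* is a colimit-preserving nonunital symmetric monoidal functor; its target need not be stable.

Write $\mathbb L$ for the spectral Lie operad and $F:C\to\mathrm{Lie}(C)$ for the free algebra functor. For any category $Z$, let $\mathrm{Fam}(Z)$ be the category of pairs $(S,A)$ of a space $S$ and a functor $A:S\to Z$.

### Previous results

The operad $\mathbb L$ is due to Salvatore and Ching. Quillen modelled simply connected rational spaces by Lie algebras. Heuts [H1] identified the category $\mathcal S_{v_n}$ of $v_n$-periodic spaces with $\mathrm{Lie}(\mathrm{Sp}_{T(n)})$, and Shi computed its costabilization.

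The closest results I know are those of Blans and Heuts [BH]. Using Goodwillie calculus, they transfer several theorems from pointed spaces to $\mathrm{Lie}(\mathrm{Sp})$: the commutator cofiber sequence, the James and Hilton–Milnor theorems, and universality of weakly contractible colimits. They also characterize $\mathbb L$, among reduced operads in spectra, by the existence of a coherent monoidal structure on $F$ taking $\otimes$ to $\wedge$.

Separately, Hoyois [Ho1] proved Joyal's conjecture that $\mathrm{Fam}(C)$ is an ∞-topos for stable presentable $C$.

### New results

This paper explains why Lie algebras behave like pointed spaces, and why algebras over other operads do not.

**Theorem A.** For every tensor category $C$, the category $\mathrm{Fam}(\mathrm{Lie}(C))$ is an ∞-topos. Its full subcategory of ∞-connected objects is $\mathrm{Lie}(C)$.

**Theorem B (main theorem).** The functor $F$ has a tensor structure, natural in $C$. For every ∞-topos $\mathcal E$, composition with $F$ gives an equivalence of categories
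$$\{\text{left exact left adjoints }\mathrm{Fam}(\mathrm{Lie}(C))\to\mathcal E\}\ \simeq\ \{\text{tensor functors }C\to(\mathcal E_*,\wedge)\}.$$

So spectral Lie algebras arise by freely generating an ∞-topos from a tensor category. This description mentions no operad, bracket or Jacobi identity.

The converse assumes no tensor product at all. An *operad on* a stable presentable category $C$ is a reduced operad whose terms are multilinear functors $C^n\to C$ (see §3). For $C=\mathrm{Sp}$ this is an ordinary reduced operad.

**Theorem C.** For an operad $O$ on $C$, the following are equivalent.

1. $A\times-$ preserves pushouts for every $O$-algebra $A$.
2. Pushouts of $O$-algebras are universal (Mather's second cube lemma).
3. $\mathrm{Fam}(\mathrm{Alg}_O(C))$ is an ∞-topos.
4. $O$ is the spectral Lie operad $\mathbb L_\otimes$ of some tensor structure $\otimes$ on $C$.

Moreover, $\otimes\mapsto\mathbb L_\otimes$ is an equivalence from the space of tensor structures on $C$ to the space of such operads.

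**Corollary D.**

1. Some ∞-topos contains a nonterminal ∞-connected object whose suspension is terminal.
2. If $C$ has a unit, then $\mathrm{Aut}(\mathrm{Lie}(C))\simeq\mathrm{Aut}^\otimes(C)$. In particular, the spaces of autoequivalences of $\mathrm{Lie}(\mathrm{Sp})$ and of $\mathcal S_{v_n}$, for $n\ge1$, are contractible.
3. $\mathbb L$ is the only reduced operad in spectra with $O(2)\simeq\mathbb S^{-1}$ whose algebras satisfy Mather's lemma. Its automorphism space is $GL_1(\mathbb S)$.

Part 1 refutes, for general ∞-topoi, the *plus principle* that simply connected acyclic objects are contractible. Its validity was raised in [Ho2] and [BJR]. By Shulman's theorem that every ∞-topos models homotopy type theory, the principle is unprovable there.

To my knowledge these results are new, although I could not search the literature and cite from memory. I recall that Lurie advocated an "equation-free" description of Lie algebras in lectures, but I know no written account. The proofs below use neither the chain rule nor the results that [BH] defers to forthcoming work.

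## 2. Categorical preliminaries

*Linear* means colimit-preserving, and *multilinear* means linear in each variable. A *contractible colimit* is one with weakly contractible index category. A functor between cocomplete categories is linear if it preserves the initial object and contractible colimits, or if it preserves finite coproducts and sifted colimits. We enlarge the universe when necessary.

### Distributive categories

A pointed presentable category $Z$ is *distributive* if each $A\times-$ preserves contractible colimits. Let $\mathrm{Dist}$ be the category of these, with linear functors that preserve finite products.

We call $Z$ a *locus* if
$$Z_{/\operatorname{colim}B_i}\longrightarrow\lim Z_{/B_i}$$
is an equivalence for every contractible colimit. Full faithfulness of this functor is equivalent to universality of the colimit, so loci are distributive. If $\mathcal E$ is an ∞-topos, then $\mathcal E_*$ is a locus.

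The category $\mathrm{Fam}(Z)$ is presentable and contains $Z$ as the families over a point.

**Lemma 2.1.**

(a) For cocomplete $\mathcal E$, linear functors $\mathrm{Fam}(Z)\to\mathcal E$ correspond by restriction to functors $Z\to\mathcal E$ preserving contractible colimits.

(b) (Hoyois [Ho1]) If $Z$ is a locus, then $\mathrm{Fam}(Z)$ is an ∞-topos.

*Proof of (a).* $\mathrm{Fam}(Z)$ freely adjoins space-indexed colimits to $Z$. A functor $K$ extends by $(S,A)\mapsto\operatorname{colim}_S KA_s$.

The colimit of a diagram $(S_i,A_i)$ has base $S=\operatorname{colim}S_i$. Its value at $s$ is the colimit of the objects $A_{i,x}$ over the category of pairs $(i,\ x\in S_i\times_S\{s\})$. This category is weakly contractible, because colimits of spaces are universal. So the extension is linear exactly when $K$ preserves contractible colimits. ∎

If $Z$ is distributive, it follows that products in $\mathrm{Fam}(Z)$ are bilinear. Hence $\mathrm{Fam}(Z)_*$ has its usual smash product. The kernel of $\mathrm{Fam}(Z)_*\to\mathcal S_*$ is $Z$. This makes $(Z,\wedge)$ a nonunital commutative algebra in $\mathrm{Pr}^L$, functorially in $\mathrm{Dist}$.

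For $Z=\mathcal E_*$ this is the usual structure, because the colimit functor $\mathrm{Fam}(\mathcal E_*)\to\mathcal E$ is linear and preserves finite products.

The inclusion $\mathrm{Pr}^L_{\rm st}\subset\mathrm{Pr}^L$ has a left adjoint $\mathrm{Sp}\otimes-$. It also has a right adjoint, the *costabilization* $\mathrm{Fun}^L(\mathrm{Sp},-)$. Both adjunctions lift to nonunital commutative algebras. If $G:D\to Z$ is the costabilization, composition with $G$ is an equivalence on categories of multilinear functors from stable presentable categories.

### Coalgebras

For a tensor category $D$, let $\mathrm{Co}(D)$ be the presentable category of noncounital cocommutative coalgebras. Its colimits are computed in $D$, and its product is $A\oplus A'\oplus(A\otimes A')$. So it is distributive.

**Proposition 2.2.** There is a natural equivalence
$$\mathrm{Map}_{\rm Dist}(Z,\mathrm{Co}(D))\simeq\mathrm{Map}^\otimes(\mathrm{Sp}\otimes Z,D),$$
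compatible with the underlying functors $Z\to D$.

*Proof.* Let $D^+=\mathrm{Sp}\times D$ be the unitalization of $D$, and let $D^{\rm aug}$ be the fiber of $D^+\to\mathrm{Sp}$ over $\mathbb S$. This is $D$ with the product $V\oplus W\oplus (V\otimes W)$. Its counital coalgebras form $\mathrm{Co}(D)$ [HA, 5.4.4.10].

A functor from $Z$ to a stable category splits uniquely as a constant functor plus one that vanishes at $*$. By Lemma 2.1(a), the map $(\mathrm{Sp}\otimes Z)^+\to\mathrm{Sp}\otimes\mathrm{Fam}(Z)$ is therefore an equivalence. Thus the following data are naturally equivalent:

- a morphism $Z\to\mathrm{Co}(D)$ in $\mathrm{Dist}$;
- a symmetric monoidal functor $(Z,\times)\to D^{\rm aug}$ preserving contractible colimits (Fox's theorem; [HA, 2.4.3.18, 3.2.4.7]);
- a linear symmetric monoidal functor $\mathrm{Fam}(Z)\to D^+$ over $\mathrm{Sp}$ (Lemma 2.1(a) and [HA, 4.8.1.10]);
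- a map of augmented algebras $(\mathrm{Sp}\otimes Z)^+\to D^+$;
- a tensor functor $\mathrm{Sp}\otimes Z\to D$. ∎

Coalgebras are sections of a fibration over the category $\mathrm{Surj}$ of pointed finite sets and surjections. The end formula for maps of sections gives
$$\mathrm{Map}_{\rm Co}(H,A)\simeq\lim_{(\alpha:\langle m\rangle\to\langle n\rangle)\in\mathrm{Tw}(\mathrm{Surj})}\ \prod_{j=1}^n\mathrm{Map}(H,A^{\otimes\alpha^{-1}(j)}).\tag{1}$$

**Lemma 2.3.** If $\mathrm{Map}(H,A^{\otimes k})\simeq *$ for all $k\geq2$, then $\mathrm{Map}_{\rm Co}(H,A)\simeq\mathrm{Map}(H,A)$.

*Proof.* Let $\phi$ be the diagram in (1). Restrict it to the arrows with target $\langle1\rangle$, and right Kan extend back. The value at $\alpha$ is $\prod_\chi\phi(\chi\alpha)$, where $\chi:\langle n\rangle\to\langle1\rangle$ corresponds to a nonempty subset of $\{1,\dots,n\}$.

Only singletons contribute, so this value is $\phi(\alpha)$. We may therefore compute the limit on arrows with target $\langle1\rangle$. Among these the identity is initial. ∎

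### A vanishing lemma

Let $B$ be stable and $Z$ pointed. Call $K:B^n\to Z$ *diagonal* if
$$K(V_1,\dots,V_n)=P(V_1,\dots,V_n,V_i)$$
for some $i$ and some functor $P$ that vanishes when its $i$th or its last argument is zero. Call $K$ *negligible* if it is diagonal or independent of some variable.

**Lemma 2.4.** If $H:B^n\to Z$ preserves finite coproducts in each variable and $K$ is negligible, then $\mathrm{Nat}(H,K)\simeq *$.

*Proof.* Inserting zero is both left and right adjoint to forgetting a variable. So if one of two functors is independent of a variable, transformations between them may be computed after setting that variable to zero. This settles the case where $K$ is independent of a variable.

In the diagonal case, the adjunction between the diagonal and $\oplus$ gives, suppressing the other variables,
$$\mathrm{Nat}(H,K)\simeq\mathrm{Nat}\big(H(V)\vee H(V'),P(V,V')\big).$$
Both factors are contractible by the same observation. ∎

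Lemmas 2.3 and 2.4 show that, for $B$ stable and presentable,
$$\mathrm{Fun}^L(B,\mathrm{Co}(D))\to\mathrm{Fun}^L(B,D)\quad\text{is fully faithful.}\tag{2}$$

## 3. Operads on stable categories

We use the functor symmetric sequences of [BB, §3]. For stable presentable $B$ and $C$, put
$$\mathrm{Sym}\,B=\bigoplus_{n\geq1}(B^{\otimes n})_{h\Sigma_n},\qquad \mathrm{An}(B,C)=\mathrm{Fun}^L(\mathrm{Sym}\,B,C).$$
Thus $\mathrm{Sym}\,B$ is the free tensor category on $B$. An object $M\in\mathrm{An}(B,C)$ is a sequence of symmetric multilinear functors $M_n:B^n\to C$.

These categories are the mapping categories of an (∞,2)-category, whose composition $\circ$ is the usual sum over partitions. The assignment
$$\Lambda M(V)=\bigoplus_n M_n(V,\dots,V)_{h\Sigma_n}$$
takes $\circ$ to composition of functors. It is linear. It is also conservative, since $M_n$ is a retract of the $n$th cross-effect of $\Lambda M$. The category $\mathrm{An}(B^n,C)$ is graded by *weights* in $\mathbb N^n\setminus0$.

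An *operad on $C$* is an algebra $O$ in $\mathrm{An}(C,C)$ whose unit $\mathrm{id}\to O_1$ is an equivalence. Let $\mathcal M$ be $C$ or $\mathrm{An}(B,C)$, and let $Y=\mathrm{Alg}_O(\mathcal M)$ be the category of left $O$-modules in $\mathcal M$. There are adjunctions $F\dashv U$ and $\cot\dashv\mathrm{triv}$, with $\cot=\mathrm{id}\circ_O-$ and $\cot F\simeq\mathrm{id}$.

We recall four standard facts.

**(O1)** $U$ is conservative and preserves limits and sifted colimits. Every algebra is a geometric realization of free ones. Products in $Y$ preserve sifted colimits.

**(O2)** $\cot$ induces an equivalence $\mathrm{Sp}\otimes Y\simeq\mathcal M$.

Indeed, the stabilization of $U$ is a conservative right adjoint with unit $V\to\operatorname{colim}_k\Omega^kUF\Sigma^kV$. This unit is an equivalence, because the terms of arity at least two have zero linearization.

**(O3)** Let $\mathcal M=\mathrm{An}(B,C)$. In each weight, $UA$ has a natural finite filtration whose quotients are the corresponding components of $O_k(\cot A,\dots,\cot A)_{h\Sigma_k}$. In particular, $\cot$ is conservative.

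To see this, filter the right module $O$ by arity in $A=O\circ_OA$, as in Harper–Hess and Francis–Gaitsgory. Each layer is a trivial right module, and arities greater than $k$ contribute nothing in total weight at most $k$.

**(O4)** Let $N$ be an object of a category right-tensored over $\mathrm{An}(C,C)$. Suppose $M\mapsto\mathrm{Map}(N\circ M,N)$ is represented by $\mathrm{End}(N)$. Then $\mathrm{End}(N)$ is an algebra, and right $O$-module structures on $N$ are algebra maps $O\to\mathrm{End}(N)$ [HA, §4.7.1].

This applies to a linear functor $G:C\to Z$ with right adjoint $R$, where $Z$ is pointed and presentable. By the diagonal–sum adjunction, $\mathrm{End}(G)_n$ is the terminal multilinear functor mapping to $RG(V_1\oplus\dots\oplus V_n)$. Right $O$-module structures on $G$ are lifts of $R$ to $\mathrm{Alg}_O(C)$. Equivalently, they are linear functors $\Psi:\mathrm{Alg}_O(C)\to Z$ with $\Psi F\simeq G$.

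**Definition.** Such a $\Psi$ is *tight* if the map
$$\mathrm{Nat}\big(H,O_n(gV_1,\dots,gV_n)\big)\to\mathrm{Nat}\big(GH,G(gV_1\oplus\dots\oplus gV_n)\big)\tag{3}$$
is an equivalence for every stable presentable $B$, linear $g:B\to C$, and multilinear $H:B^n\to C$. Taking $g=\mathrm{id}$ shows that $O\simeq\mathrm{End}(G)$ in this case.

### The Lie operad

The category $\mathrm{Seq}=\mathrm{Sym}(\mathrm{Sp})$ of nonunital symmetric sequences is the free tensor category on one object. Hence $(\mathrm{Seq},\circ)$ acts naturally on every tensor category $C$.

It also acts on $\mathrm{An}(C,C)$ with its convolution product, compatibly with precomposition and evaluation. This gives a monoidal functor $\mathrm{Seq}\to\mathrm{An}(C,C)$. It sends $\mathbb L$ to the operad $\mathbb L_\otimes$ with terms $\mathbb L(n)\otimes V_1\otimes\dots\otimes V_n$.

Besides $\mathbb L(2)\simeq\mathbb S^{-1}$, Theorems A–C use one fact about $\mathbb L$. It is Koszul duality for left modules ([H2, Theorem 14.17]; see [BH, §§2.2–2.3]).

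**(K)** There is an equivalence $\kappa:\mathrm{Lie}(\mathrm{Seq})\simeq\mathrm{Co}(\mathrm{Seq})$ lifting $\cot$, compatible with the right action of $(\mathrm{Seq},\circ)$.

In particular, $\kappa(\mathbb L)$ is a right $\mathbb L$-module in coalgebras. The bar construction $\mathrm{CE}(A)=\kappa(\mathbb L)\circ_{\mathbb L}A$ defines a linear functor
$$\mathrm{CE}:\mathrm{Lie}(C)\to\mathrm{Co}(C).$$
It lifts $\cot$, is natural in $C$, and equals $\kappa$ for $C=\mathrm{Seq}$.

## 4. Descent

**Proposition 4.1.** Let $Y=\mathrm{Alg}_O(C)$. If each $A\times-$ preserves pushouts, then $Y$ is a locus.

*Proof.* The functor $A\times-:Y\to Y_{A/}$ preserves the initial object, pushouts and sifted colimits. So it is linear, and $Y$ is distributive.

*Slices are categories of actions.* Send a monoid $\Gamma$ acting on $K$ to the arrow $|\Gamma^\bullet\times K|\to|\Gamma^\bullet|$. This functor has a right adjoint, which sends $E\to B$ to the Čech nerve of $*\to B$ together with its pullback to $E$.

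In a stable category this adjunction is an equivalence: it amounts to rotating a cofiber sequence. The conservative functor $U$ commutes with both adjoints, so it is also an equivalence in $Y$. We obtain
$$\Omega:Y\simeq\mathrm{Mon}(Y),\qquad Y_{/B}\simeq\mathrm{LMod}_{\Omega B}(Y).$$
Pullback corresponds to restriction of actions, and the fiber functor $\mathrm{fib}:Y_{/B}\to Y$ corresponds to forgetting the action.

*Universality.* Since $\Omega B\times-$ preserves contractible colimits, so does $\mathrm{fib}$ [HA, 4.2.3.5]. The fiber functors are conservative and commute with base change. Hence base change preserves contractible colimits.

*Actions are representable.* Fix $K\in Y$. In presheaves on $Y$, actions on $K$ are classified by the monoid $\mathcal H(A)=\mathrm{Map}(A\times K,K)$. Restriction along $*\to A$ maps $\mathcal H$ to the constant monoid $\mathrm{Map}(K,K)$. Let $\mathcal H^0$ be the fiber over the identity.

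The presheaf $\mathcal H^0$ sends $*$ to a point and contractible colimits to limits. So it is represented by a monoid in $Y$. The space of monoid maps from a representable monoid $\Gamma$ to a constant one is contractible, since it is computed by evaluating at $*$. Therefore the space of $\Gamma$-actions on $K$ is $\mathrm{Map}_{\mathrm{Mon}(Y)}(\Gamma,\mathcal H^0)$.

*Effectivity.* Let $B=\operatorname{colim}B_i$ be a contractible colimit. By universality, $Y_{/B}\to\lim Y_{/B_i}$ is fully faithful. On maximal subgroupoids, both sides lie over $Y^\simeq$ through $\mathrm{fib}$. The map on fibers over $K$ is
$$\mathrm{Map}(\Omega B,\mathcal H^0)\to\lim\mathrm{Map}(\Omega B_i,\mathcal H^0).$$
This is an equivalence because $\Omega:Y\to\mathrm{Mon}(Y)$ is one. So the functor is also essentially surjective. ∎

**Proposition 4.2.** $\mathrm{Lie}(C)$ is distributive, and $\mathrm{CE}$ preserves finite products.

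*Proof.* By (O1), it suffices to show that
$$(A\times B)\sqcup_A(A\times B')\to A\times(B\vee B'),\qquad \mathrm{CE}(A\times B)\to\mathrm{CE}A\times\mathrm{CE}B$$
are equivalences for free $A,B,B'$. Both maps are compatible with tensor functors. So we may assume that $A,B,B'$ are free on the three generators of $\mathrm{Sym}(\mathrm{Sp}^3)$.

The fold functor $\mathrm{Sym}(\mathrm{Sp}^3)\to\mathrm{Seq}$ is conservative, being a sum of inductions along inclusions of finite groups. In $\mathrm{Seq}$, both assertions follow from (K). ∎

By Proposition 2.2 and (O2), $\cot$ is now a tensor functor, natural in $C$. It identifies $\mathrm{Sp}\otimes\mathrm{Lie}(C)$ with $C$ as a tensor category.

**Proof of Theorem A.** Propositions 4.1 and 4.2 and Lemma 2.1(b) show that $\mathrm{Fam}(\mathrm{Lie}(C))$ is an ∞-topos.

Every map of Lie algebras is an effective epimorphism, as one checks after applying $U$. The inclusion into families preserves pullbacks and realizations. Applying this to $A\to *$ and all its iterated diagonals shows that every Lie algebra $A$ is ∞-connected.

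Conversely, the projection to spaces is a left exact left adjoint. So an ∞-connected family has contractible base. ∎

**Lemma 4.3.** If $X$ is a locus, every morphism $\Phi:\mathrm{Lie}(C)\to X$ in $\mathrm{Dist}$ is left exact.

*Proof.* Let $P=A\times_BA'$. Let $B_\bullet$ be the Čech nerve of $*\to B$, and let $A_\bullet,A'_\bullet,P_\bullet$ be its pullbacks. They realize to $B,A,A',P$.

Each vertex of $[n]$ gives an equivalence $A_n\simeq B_n\times A_0$. Since $\Phi$ preserves products, $\Phi A_\bullet\to\Phi B_\bullet$ is a cartesian transformation. Descent in $X$ gives $\Phi A_n\simeq\Phi B_n\times_{\Phi B}\Phi A$, and likewise for $A'$ and $P$.

Since $P_n\simeq B_n\times A_0\times A_0'$, the map $\Phi P\to\Phi A\times_{\Phi B}\Phi A'$ becomes an equivalence over every $\Phi B_n$. By universality it is an equivalence. ∎

## 5. Recognition

The first lemma extends the commutator sequence of [BH].

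**Lemma 5.1.** If $\mathrm{Alg}_O(C)$ is distributive, then
$$FO_2(V,W)\to FV\vee FW\to FV\times FW$$
is a cofiber sequence, for $V,W$ in $C$ or in $\mathrm{An}(B,C)$. Hence $FV\wedge FW\simeq F\Sigma O_2(V,W)$.

*Proof.* It suffices to treat the universal case, where $V$ and $W$ are the projections in $\mathrm{An}(C^2,C)$. The product vanishes in weight $(1,1)$, so the composite is uniquely null. Let $Q$ be the cofiber of the first map.

The map $Q\to FV\times FW$ is an equivalence in weights $(1,0)$, $(0,1)$ and $(1,1)$, where both sides are $V$, $W$ and $0$ respectively. The bar construction shows that it remains an equivalence in those weights after applying $\cot$.

The object $\cot Q$ has no other weights. Neither does $\cot(FV\times FW)$: its associated functor preserves pushouts in each variable, so its higher cross-effects in each variable vanish. Now use conservativity of $\cot$ from (O3). ∎

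**Proposition 5.2.** Let $D$ be a tensor category and $O$ an operad on $D$ with $\mathrm{Alg}_O(D)$ distributive. Every morphism $\Psi:\mathrm{Alg}_O(D)\to\mathrm{Co}(D)$ in $\mathrm{Dist}$ that lifts $\cot$ is tight.

*Proof.* Fix $B,g,H$ as in (3). Choose $\lambda$ such that $B$ is $\lambda$-compactly generated, and let $B_0$ be its subcategory of $\lambda$-compact objects. Transformations out of multilinear functors can be computed on $B_0^n$. Put
$$\mathcal G=\mathrm{An}(B^n,D),\qquad Y'=\mathrm{Alg}_O(\mathcal G),\qquad\mathcal F=\mathrm{Fun}(B_0^n,D),$$
and give $\mathcal F$ the pointwise tensor product.

The functor $Y'\to\mathrm{Fun}(B_0^n,\mathrm{Alg}_O(D))$ is conservative, linear and left exact. So $Y'$ is distributive. By (O2), $\mathcal G$ acquires a tensor product, and this product adds weights by Lemma 5.1.

By Proposition 2.2, applying $\Psi$ pointwise factors as
$$Y'\xrightarrow{\Psi'}\mathrm{Co}(\mathcal G)\to\mathrm{Co}(\mathcal F).$$
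Here $\Psi'$ is a morphism in $\mathrm{Dist}$ lifting $\cot$. The second functor comes from a tensor structure on $\Lambda:\mathcal G\to\mathcal F$.

Regard $H$ as an object of $\mathcal G$ of weight $\mathbf 1=(1,\dots,1)$, and put $V=\bigoplus_i g\circ\mathrm{pr}_i$. Then (3) is the composite
$$\mathrm{Map}_{Y'}(FH,FV)\to\mathrm{Map}_{\mathrm{Co}(\mathcal G)}(\Psi'FH,\Psi'FV)\to\mathrm{Map}_{\mathrm{Co}(\mathcal F)}(\Lambda\Psi'FH,\Lambda\Psi'FV).$$

*The second map is an equivalence.* By (1), it suffices to compare $\mathrm{Map}(H,V^{\otimes k})$ in $\mathcal G$ and in $\mathcal F$. Expand $V^{\otimes k}$ as a finite sum of words.

A word using each letter exactly once is multilinear, and the two mapping spaces agree. For every other word both are contractible: in $\mathcal G$ by weight, and in $\mathcal F$ by Lemma 2.4.

*The first map is an equivalence.* We prove this with $FV$ replaced by any $A\in Y'$. Call a weight *square-free* if all its entries are at most one.

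First let $A=\mathrm{triv}N$. Both sides preserve finite products. So we may assume that $N$ is concentrated in a single square-free weight, or entirely in weights that are not square-free. In either case $\mathbf 1$ is not a sum of two or more weights of $N$.

The bar construction then shows that $N\to\cot A$ is an equivalence in weight $\mathbf1$. It also shows that $(\cot A)^{\otimes k}$ vanishes in that weight for $k\geq2$. By Lemma 2.3, both sides are $\mathrm{Map}(H,N)$.

For general $A$, use the resolution $A\to A^\bullet=(\mathrm{triv}\,\cot)^{\bullet+1}A$. It splits after applying $\cot$, and hence after applying any functor of $\cot$. By (O3), $A\simeq\mathrm{Tot}\,A^\bullet$. By (1), the functor $\mathrm{Map}(\Psi'FH,\Psi'-)$ also takes this resolution to a limit diagram. Each $A^k$ is trivial, so the previous case applies. ∎

**Proof of Theorem C.** Section 4 gives (4)⇒(1)⇒(3). The inclusion into families preserves pullbacks and pushouts, so (3)⇒(2). Clearly (2)⇒(1).

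Let $\mathcal T$ be the space of triples $(\otimes,O,\Psi)$ in which $\mathrm{Alg}_O(C)$ is distributive and $\Psi:\mathrm{Alg}_O(C)\to\mathrm{Co}(C,\otimes)$ is a morphism in $\mathrm{Dist}$ lifting $\cot$.

Fix $O$. By Proposition 2.2, the remaining data are a tensor structure on $C$ and a tensor structure on the equivalence $\mathrm{Sp}\otimes\mathrm{Alg}_O(C)\simeq C$. These form a contractible space. So $\mathcal T$ is equivalent to the space of operads satisfying (1).

Fix $\otimes$ instead. By formula (2), the space of linear sections $t$ of $\mathrm{Co}(C)\to C$ is contractible, since it contains $\mathrm{CE}\circ F$. By (O2) and (O4), a linear lift $\Psi$ of $\cot$ is therefore the same as an algebra map $O\to\mathrm{End}(t)$.

For a point of $\mathcal T$, this map is an equivalence by Proposition 5.2. So the fiber of $\mathcal T$ over $\otimes$ is a union of components of the contractible space of pairs $(O,\ O\simeq\mathrm{End}(t))$. It is nonempty, as it contains $(\mathbb L_\otimes,\mathrm{CE})$.

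Both projections from $\mathcal T$ are thus equivalences, and $\otimes\mapsto(\otimes,\mathbb L_\otimes,\mathrm{CE})$ is a section. This proves (1)⇒(4) and the final assertion. ∎

## 6. The operad of a locus

**Proposition 6.1.** Let $X$ be a locus with costabilization $G:D\to X$, and let $O=\mathrm{End}(G)$. Then $O$ is an operad on $D$, and $\mathrm{Alg}_O(D)$ is distributive. The linear extension $\Psi:\mathrm{Alg}_O(D)\to X$ of $G$ is tight and preserves finite products.

Step 1 below adapts the classical Ganea–Gray argument; compare Devalapurkar–Haine. Step 3 is an analogue of Lazard elimination.

*Proof.* Let $R$ be the right adjoint of $G$, and put $T=RG$.

**Step 1: the fiber of a wedge.** Products in $X$ preserve pushouts, so pushout-products preserve cobase changes. The map $*\to\Sigma A$ is a cobase change of $A\to *$. Hence there is a natural cofiber sequence
$$A\star A'\to\Sigma A\vee\Sigma A'\to\Sigma A\times\Sigma A',$$
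where $A\star A'=A\sqcup_{A\times A'}A'$ is the join.

The join preserves $*$ and contractible colimits in each variable, so it is bilinear. Take $A=G\Sigma^{-1}V$ and $A'=G\Sigma^{-1}W$. The universal property of $G$ gives a bilinear functor $b:D^2\to D$ and a cofiber sequence
$$Gb(V,W)\xrightarrow{w}GV\vee GW\to GV\times GW.\tag{4}$$

By universality, the fiber functor $X_{GW//GW}\to X$ on retractive objects is linear. So there is a functor $E(V,W)$, linear in $V$, with
$$GE(V,W)=\mathrm{fib}(GV\vee GW\to GW).$$
Applying $R$ to this split fiber sequence gives
$$T(V\oplus W)\simeq TW\oplus TE(V,W).\tag{5}$$

Adding $GW$ to the first term of (4) gives a cofiber sequence in $X_{GW//GW}$. Take fibers and lift to $D$. We get a cofiber sequence $E(b(V,W),W)\to E(V,W)\to V$, which is split by the inclusion of $GV$. Thus
$$E(V,W)\simeq V\oplus E(b(V,W),W).$$

Now let $W=\bigoplus_{j\in J}W_j$ with $J$ finite. Iterate this formula $|J|+1$ times and expand. Each remainder term repeats a letter $W_j$ inside the iterated $b$. Therefore
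$$E(V,W)\simeq\bigoplus_{S\subseteq J}E_S(V,W_S)\ \oplus\ (\text{finitely many diagonal functors}).\tag{6}$$
Here $E_S$ is the sum of $b(\dots b(V,W_{j_1})\dots,W_{j_k})$ over all orderings of $S$. It is multilinear in $V$ and $W_S=(W_j)_{j\in S}$. Every summand of (6) is linear in $V$.

**Step 2: multilinear parts.** Let $K:D^n\to D$ be a functor. Call a map $M\to K$, with $M$ multilinear, a *multilinear part* if
$$\mathrm{Nat}(H,M(N_1,\dots,N_n))\to\mathrm{Nat}(H,K(N_1,\dots,N_n))$$
is always an equivalence. Here the $N_i$ are multilinear functors in disjoint nonempty sets of variables from a stable presentable category, and $H$ is multilinear in all those variables.

Multilinear parts are unique. They are compatible with finite sums and with such substitutions. Negligible functors stay negligible under substitution, so they have multilinear part $0$ by Lemma 2.4. The unit $\mathrm{id}\to T$ is a multilinear part, by the universal property of $G$.

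Insert (6) into (5), and expand $T$ of a finite sum as the sum of its cross-effects. A cross-effect vanishes if any argument does. The terms are as follows.

- $TW$ is independent of $V$.
- Cross-effects with at least two arguments are diagonal in $V$.
- $T$ of a single summand is negligible unless that summand is $E_J$.

So $E_J$ is a multilinear part of $T(V\oplus\bigoplus_JW_j)$. By (O4), $O_n$ is a multilinear part of $T(V_1\oplus\dots\oplus V_n)$, and hence also of the cross-effect $\mathrm{cr}_nT$. In particular, $O_1=\mathrm{id}$ and $\Psi$ is tight.

Setting the variables outside $S$ to zero identifies $E_S$ with $O_{1+|S|}(V,W_S)$, compatibly with the maps to $T(V\oplus W)$. For a single letter, this identifies $O_2$ with $b$, and its structure map with $w$.

**Step 3: elimination.** Repeat the expansion with $V=V_1\oplus\dots\oplus V_m$, where $m\ge1$, using $E(V,W)=\bigoplus_iE(V_i,W)$.

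A cross-effect is negligible if it involves a diagonal summand, uses a variable in two arguments, or omits a variable. The remaining terms are
$$\mathrm{cr}_mT\big(E_{S_1}(V_1,W_{S_1}),\dots,E_{S_m}(V_m,W_{S_m})\big),\qquad J=S_1\sqcup\dots\sqcup S_m.$$
Taking multilinear parts gives an equivalence
$$\bigoplus_{J=\sqcup S_i}O_m\big(O(V_1,W_{S_1}),\dots,O(V_m,W_{S_m})\big)\ \simeq\ O(V_1,\dots,V_m,W_J).\tag{7}$$

This equivalence is operadic composition. Indeed, on each summand it corresponds to the composite
$$GO_m(E_{S_1},\dots,E_{S_m})\to\bigvee_iGE_{S_i}\to G(V\oplus W)$$
of structure maps, and this composite defines multiplication in $\mathrm{End}(G)$.

**Step 4: distributivity.** Put $Y=\mathrm{Alg}_O(D)$ and
$$E^O(V,W)=\bigoplus_{k\ge0}O_{1+k}(V,W,\dots,W)_{h\Sigma_k}.$$
The natural map
$$FE^O(V,W)\to\mathrm{fib}(FV\vee FW\to FW)$$
has multilinear coefficients (7), so it is an equivalence.

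Its source is linear in $V$. Hence $\mathrm{fib}:Y_{FW//FW}\to Y$ preserves finite coproducts of objects of the form $FV\vee FW$. Every object is a realization of these, because $U\circ\mathrm{fib}$ is monadic. Since $\mathrm{fib}$ also preserves sifted colimits, it is linear.

The functor $\mathrm{fib}$ is conservative, and its composite with $-\times FW:Y\to Y_{FW//FW}$ is the identity. So this last functor is linear. It follows that $-\times FW:Y\to Y$ preserves contractible colimits. By (O1), the same holds with $FW$ replaced by any algebra.

**Step 5: products.** By Step 2, $\Psi$ sends the first map of Lemma 5.1 to $w$. The natural nullhomotopy of the composite in (4) is unique, by Lemma 2.4. So the comparison map $\Psi(FV\times FW)\to GV\times GW$ is the equivalence supplied by (4). Taking realizations gives the result for all algebras. ∎

## 7. The universal property

We first treat free tensor categories, where the statement involves no monoidal structure on $F$. The idea is that a locus and a suitable category of coalgebras have the same operad of operations, and maps into coalgebras are known by Proposition 2.2.

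**Proposition 7.1.** For a stable presentable category $B$ and a locus $X$, restriction is an equivalence
$$\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(\mathrm{Sym}\,B),X)\simeq\mathrm{Map}^L(B,X).$$

*Proof.* Take $D$ and $O$ from Proposition 6.1, and let $Y=\mathrm{Alg}_O(D)$. Give $D$ the tensor product $\boxtimes$ of $\mathrm{Sp}\otimes Y$, and put $X_0=\mathrm{Co}(D,\boxtimes)$. Propositions 6.1, 2.2 and 5.2 give tight morphisms in $\mathrm{Dist}$,
$$X\xleftarrow{\Psi_X}Y\xrightarrow{\Psi_{X_0}}X_0.$$

Let $Z$ be either $X$ or $X_0$, and put $G_Z=\Psi_ZF$. Composition with $G_Z$ is an equivalence on multilinear functors from stable presentable categories. For $X$ this is the property of costabilization. For $X_0$ it follows from (2), since $G_{X_0}$ is a section of the forgetful functor.

Let $C$ be any tensor category. Let $\mathcal B$ be the space of pairs consisting of a linear functor $g:C\to D$ and a right $\mathbb L_\otimes$-module structure on
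$$O\circ g\in\mathrm{Alg}_O(\mathrm{An}(C,D)).$$
By (O4), such a pair gives a linear functor $\Phi:\mathrm{Lie}(C)\to Y$ with $\Phi F\simeq Fg$. Composing with $\Psi_Z$ gives a map
$$\mathcal B\to\mathrm{Map}^L(\mathrm{Lie}(C),Z)\tag{8}$$
over $\mathrm{Map}^L(C,D)\simeq\mathrm{Map}^L(C,Z)$.

*The map (8) is an equivalence.* On the fiber over $g$, it is induced by the algebra map $\mathrm{End}(O\circ g)\to\mathrm{End}(G_Zg)$. This map represents
$$\mathrm{Map}(g\circ M,O\circ g)\to\mathrm{Nat}(G_Zg\,\Lambda M,G_Zg),\qquad M\in\mathrm{An}(C,C).$$
Both sides take colimits in $M$ to limits. So it suffices to consider a symmetric sequence freely generated by one multilinear functor $H_0:C^n\to C$. In that case the map is (3) with $H=gH_0$, which is an equivalence by tightness.

*Preservation of products does not depend on $Z$.* Let $\beta:g(\mathbb L_\otimes)_2\to O_2(g,g)$ be the binary component of the module structure. Apply Lemma 5.1 in $\mathrm{Lie}(C)$ and in $Y$. The product comparison for $\Psi_Z\Phi$ at $(FV,FW)$ becomes the map of cofibers induced by the factorization
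$$G_Zg(\mathbb L_\otimes)_2(V,W)\xrightarrow{G_Z\beta}G_ZO_2(gV,gW)\to G_Z(gV\oplus gW).$$
The nullhomotopies agree by Lemma 2.4.

If $\beta$ is invertible, so is this comparison. Conversely, if the comparison is invertible, collapsing $G_Z(gV\oplus gW)$ shows that $G_Z\Sigma\beta$ is invertible, and hence so is $\beta$. Preservation of products can be checked on free algebras. Thus $\Psi_Z\Phi$ preserves products exactly when $\beta$ is invertible.

We obtain equivalences over $\mathrm{Map}^L(C,D)$:
$$\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(C),X)\simeq\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(C),X_0)\simeq\mathrm{Map}^\otimes(C,(D,\boxtimes)).$$
The second comes from Propositions 2.2 and 4.2. For $C=\mathrm{Sym}\,B$, restriction identifies the last space with $\mathrm{Map}^L(B,D)\simeq\mathrm{Map}^L(B,X)$. ∎

Every tensor category is functorially the realization of its bar resolution $C_\bullet=\mathrm{Sym}^{\bullet+1}C$. This realization is also a colimit in $\mathrm{Pr}^L$, since sifted colimits of algebras are computed on underlying objects.

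**Lemma 7.2.** $F:C\to\mathrm{Lie}(C)$ has a tensor structure, natural in $C$, with $\cot\circ F\simeq\mathrm{id}$ as tensor functors.

*Proof.* First let $C=\mathrm{Sym}\,B$. Its weight $n$ part is $(B^{\otimes n})^{h\Sigma_n}$, whose limits and colimits are computed in $B^{\otimes n}$. There the weight $n$ part of $V^{\otimes k}$ is a sum indexed by surjections $\{1,\dots,n\}\to\{1,\dots,k\}$. The group $\Sigma_k$ permutes these freely, and there are none for $k>n$. Therefore
$$UFV\simeq\prod_{k\geq1}(\mathbb L(k)\otimes V^{\otimes k})^{h\Sigma_k}.$$

For linear $H,K:\mathrm{Sp}\to C$, Lemma 2.4 now gives $\mathrm{Nat}(FH,FK)\simeq\mathrm{Nat}(H,K)$. So $F$ identifies $C$ with a full subcategory $C'$ of the costabilization of $\mathrm{Lie}(C)$. This subcategory is closed under colimits, and under smash products by Lemma 5.1.

The composite of tensor functors $C'\to\mathrm{Lie}(C)\xrightarrow{\cot}C$ is an equivalence. Inverting it gives the required structure on $F$. The construction is natural for all tensor functors between free tensor categories, since these commute with $F$ and so preserve the subcategories $C'$.

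For arbitrary $C$, take the composite
$$C\simeq|C_\bullet|\to|\mathrm{Lie}(C_\bullet)|\to\mathrm{Lie}(C)$$
of nonunital commutative algebras in $\mathrm{Pr}^L$. By naturality, its underlying functor is $F$ and its composite with $\cot$ is the identity. ∎

**Lemma 7.3.** For distributive $X$,
$$\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(C),X)\simeq\mathrm{Tot}\,\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(C_\bullet),X).$$

*Proof.* Let $f_i:C_i\to C$ be the augmentations. A colimit in $\mathrm{Pr}^L$ is the limit along right adjoints. In these terms, $|\mathrm{Lie}(C_\bullet)|\to\mathrm{Lie}(C)$ sends a compatible family $(A_i)$ to $|f_\bullet A_\bullet|$. Its right adjoint sends $A$ to $(f_i^RA)$.

The functor $U$ commutes with tensor functors, with their right adjoints, and with realizations. So it carries the unit and counit of this adjunction to those of the equivalence $|C_\bullet|\simeq C$. Since $U$ is conservative, $|\mathrm{Lie}(C_\bullet)|\simeq\mathrm{Lie}(C)$ in $\mathrm{Pr}^L$.

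It remains to see that a linear functor $\mathrm{Lie}(C)\to X$ preserves products if its restriction to $\mathrm{Lie}(C_0)$ does. This can be checked on free algebras, and all of them come from $\mathrm{Lie}(C_0)$. ∎

**Theorem 7.4.** For every tensor category $C$ and every locus $X$, composition with $F$ is an equivalence
$$\mathrm{Map}_{\rm Dist}(\mathrm{Lie}(C),X)\simeq\mathrm{Map}^\otimes(C,(X,\wedge)).$$
That is, $\mathrm{Lie}$ is left adjoint to costabilization of loci.

*Proof.* The map is natural in $C$ by Lemma 7.2. For $C=\mathrm{Sym}\,B$, both sides restrict by equivalences to $\mathrm{Map}^L(B,X)$, by Proposition 7.1. The general case follows from Lemma 7.3. ∎

**Proof of Theorem B.** Put $Y=\mathrm{Lie}(C)$, and apply Theorem 7.4 and Lemma 4.3 to $\mathcal E_*$. Tensor functors $C\to\mathcal E_*$ correspond to left exact linear functors $Y\to\mathcal E_*$. Since $Y$ is pointed, these are the left exact functors $K:Y\to\mathcal E$ that preserve contractible colimits.

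By Lemma 2.1(a), it remains to show that the linear extension of such a $K$ to $\mathrm{Fam}(Y)$ preserves pullbacks. Consider a cospan with middle term $(S,B)$. Since $\mathcal E_{/S}\simeq\mathrm{Fun}(S,\mathcal E)$, we may work over each point of $S$ and assume $S=*$. Universality of colimits in $\mathcal E$ then gives
$$\Big(\operatorname*{colim}_{S_1}KA_s\Big)\times_{KB}\Big(\operatorname*{colim}_{S_2}KA'_t\Big)\simeq\operatorname*{colim}_{S_1\times S_2}K(A_s\times_BA'_t),$$
as required.

This proves the equivalence on maximal subgroupoids. Applying it to the ∞-topoi $\mathrm{Fun}([n],\mathcal E)$ proves the equivalence of categories. ∎

## 8. Proof of Corollary D

**Part 1.** Identify $\mathrm{Lie}(\mathrm{Mod}_{\mathbb Q})$ with the category of unbounded dg Lie algebras, and write $\mathrm{Fr}$ for the free functor in the classical grading. Let $V=\mathbb Q\{e,f,h\}$ in degree zero. Define $\varphi:\mathrm{Fr}V\to\mathrm{Fr}V$ by
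$$e\mapsto2e-[h,e],\qquad f\mapsto2f+[h,f],\qquad h\mapsto h-[e,f].$$
Let $A$ be its cofiber. The surjection $\mathrm{Fr}V\to\mathfrak{sl}_2$ factors through $A$, so $A\not\simeq0$.

The endomorphism $\Sigma\varphi$ of $\mathrm{Fr}(V[1])$ is determined up to homotopy by its effect on $H_1=V$. This group is also $H_1$ of the derived indecomposables. So the effect is the linear part of $\varphi$, namely $\mathrm{diag}(2,2,1)$.

Hence $\Sigma\varphi$ is invertible and $\Sigma A\simeq0$. The inclusion into families preserves pushouts, so $A$ is the required object by Theorem A.

**Part 2.** Put $Y=\mathrm{Lie}(C)$, and let $C'$ be a tensor category with a unit. We claim that
$$F\circ-:\mathrm{Map}^\otimes(C',C)\to\mathrm{Map}^\otimes(C',Y)$$
is an equivalence. It has the left inverse $\cot\circ-$. So it suffices to show that $\epsilon=F\cot$ acts as the identity on the target.

Since $C'$ is stable, $\mathrm{id}\otimes\cot:C'\otimes Y\to C'\otimes C$ is an equivalence by (O2). Hence $\mathrm{id}_{C'}\otimes\epsilon\simeq\mathrm{id}$ as tensor functors. For a tensor functor $\phi:C'\to Y$, we get natural equivalences
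$$\phi\otimes\phi\simeq\phi\otimes\epsilon\phi\simeq\epsilon\phi\otimes\epsilon\phi.$$
The unit of $C'$ gives a tensor section $\iota$ of the multiplication $\mu:C'\otimes C'\to C'$. Therefore, naturally in $\phi$,
$$\phi\simeq\mu_Y(\phi\otimes\phi)\iota\simeq\mu_Y(\epsilon\phi\otimes\epsilon\phi)\iota\simeq\epsilon\phi.$$
This proves the claim.

By Theorem 7.4, the functor $\mathrm{Lie}$ to $\mathrm{Dist}$ is thus fully faithful on tensor categories with a unit. Every autoequivalence of $Y$ is a morphism in $\mathrm{Dist}$. Unital and nonunital tensor automorphisms agree by the uniqueness of units [HA, §5.4.4]. So $\mathrm{Aut}(Y)\simeq\mathrm{Aut}^\otimes(C)$.

This space is contractible for the initial unital tensor category $\mathrm{Sp}$ and for its localizations $\mathrm{Sp}_{T(n)}$. Now use $\mathcal S_{v_n}\simeq\mathrm{Lie}(\mathrm{Sp}_{T(n)})$ from [H1].

**Part 3.** By Theorem C, $O\simeq\mathbb L_\boxtimes$ for a tensor structure $\boxtimes$ on $\mathrm{Sp}$. It satisfies
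$$V\boxtimes W\simeq\Sigma O(2)\otimes V\otimes W\simeq V\otimes W.$$
So $\mathbb S$ is a unit up to homotopy, and hence a coherent unit [HA, §5.4.4]. The unique unital tensor functor $(\mathrm{Sp},\otimes)\to(\mathrm{Sp},\boxtimes)$ then has the identity as underlying functor. Thus $O\simeq\mathbb L$.

Finally, Theorem C identifies $\mathrm{Aut}(\mathbb L)$ with the fiber of $\mathrm{Aut}^\otimes(\mathrm{Sp})\to\mathrm{Aut}(\mathrm{Sp})$. The source is contractible and the target is $\mathrm{Pic}(\mathrm{Sp})$, so the fiber is $GL_1(\mathbb S)$. ∎
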